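\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\A}{\mathbb A}\newcommand{\F}{\mathbb F}
\newcommand{\fa}{\mathfrak a}\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}\newcommand{\fp}{\mathfrak p}\newcommand{\fm}{\mathfrak m}
\newcommand{\cR}{\mathcal R}\newcommand{\cF}{\mathcal F}\newcommand{\cM}{\mathcal M}
\newcommand{\bs}{\backslash}\newcommand{\vv}{\mathrm v}
\newcommand{\Ad}{\operatorname{Ad}}\newcommand{\ev}{\operatorname{ev}}
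\newcommand{\Pic}{\operatorname{Pic}}\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}\newcommand{\Tam}{\operatorname{Tam}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\numberwithin{equation}{section}
\setcounter{tocdepth}{1}
\title{Eisenstein series on weakly spherical homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A homogeneous space $G/H$ of a reductive group over $\Q$ is weakly spherical if a proper parabolic subgroup has an open orbit on it. F.~Sato attached Dirichlet series in several variables to such a space, and conjectured that they behave like Eisenstein series. They include the zeta functions of prehomogeneous vector spaces.

We prove that these series converge for every connected $H$ for which their coefficients are finite. For reductive $H$ we prove that they continue meromorphically to the whole parameter space and satisfy functional equations. The equations relate those pairs of associated parabolic subgroups which satisfy a condition on the moment map. Examples show that neither this condition nor the reductivity of $H$ can be dropped.
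\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

Fumihiro Sato observed \cite{S95} that Eisenstein series and the zeta functions of prehomogeneous vector spaces \cite{SS} come from a single construction. Take a connected reductive group $G$ over $\Q$ and a $\Q$-subgroup $H$. The space $G/H$ is called \emph{weakly spherical} if there are a proper parabolic $\Q$-subgroup $P$ and an open double coset $\Omega=Pg_0H$. For a congruence subgroup $\Gamma\subset G(\Q)$ and a connected component $\Omega_i$ of $\Omega(\R)$, one forms the series
\begin{equation}\label{intro}
\sum_{\gamma\in\Gamma_P\bs(\Gamma\cap\Omega_i)/\Gamma_H}\vv(\gamma)\prod_j|f_j(\gamma)|^{-s_j}.
\end{equation}
The $f_j$ are the basic relative invariants of $\Omega$, and $\vv(\gamma)$ is the covolume of the stabilizer of $\gamma$. If $H(\R)$ is a maximal compact subgroup, \eqref{intro} is a value of a degenerate Eisenstein series. If $G=\GL(V)$ and $P$ is the stabilizer of a line, it is essentially a Sato--Shintani zeta function.

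Sato conjectured that these series satisfy functional equations like those of Eisenstein series \cite{S95,S97}. For $G=\GL_n$ he derived such equations \cite{S98} from the Fourier transform on prehomogeneous vector spaces \cite{S82}. For a general $G$ there is no vector space to work with. The intertwining periods of Galois symmetric pairs \cite{JLR,LR} are objects of a similar nature, but their theory uses an explicit description of all double cosets, and a weakly spherical space may have infinitely many.

The goal of this article is to prove the conjecture for every connected reductive $H$. Its statement has to be made precise, because not every pair of associated parabolics gives a functional equation. Let $P$ and $P'$ have a common Levi subgroup $M$, and view $\fa^*_\C=X^*(M)\otimes\C$ as a subspace of the coadjoint representation. I call $P$ and $P'$ \emph{linked} if there are a regular $\lambda\in\fa^*_\C$ and a $g\in G(\C)$ such that
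\[
\Ad(g)^{-1}\lambda\perp\fh,\qquad PgH\text{ and }P'gH\text{ are open}.
\]
This extends the notion of a regular prehomogeneous vector space. It is in the spirit of Knop's description of the little Weyl group by the moment map \cite{Knop}.

In \S\ref{ssdef} the series are written as $\xi_i(\varphi,\lambda)$, where $\lambda\in\fa^*_\C$ and $\varphi$ is a finite adelic datum. The standing hypotheses of \S\ref{sshyp} say that there is an open orbit and that the coefficients $\vv(\gamma)$ are finite, and they normalize the characters of $H$.

\begin{theorem*}
Under these hypotheses:
\begin{enumerate}
\item The series $\xi_i(\varphi,\lambda)$ converge absolutely in a non-empty tube domain.
\item If $H$ is reductive, they continue meromorphically to all of $\fa^*_\C$.
\item If $H$ is reductive and $P'$ is linked to $P$, then
\[
\xi_i(\varphi,\lambda)=\sum_j\beta_{ij}(\lambda)\,\xi'_j(c(\lambda)\varphi,\lambda).
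\]
Here the $\xi'_j$ are the series of $P'$, $c(\lambda)$ is the finite part of Langlands' intertwining operator, and the matrix $\beta(\lambda)$ depends only on the real place.
\end{enumerate}
\end{theorem*}

The opposite parabolic is linked to $P$ whenever the generic stabilizer is reductive, and every $P'$ is linked to $P$ if $H$ is symmetric. Statement (3) fails for an unlinked pair in the case $\SL_2\subset\SL_3$, and (2) fails for a certain solvable $H$. I do not address whether, for non-reductive $H$, functional equations hold on a smaller domain, as they do for regular prehomogeneous vector spaces \cite{S82}.

To my knowledge (1) and (2) are new in this generality even for prehomogeneous vector spaces. Convergence was proved by Saito \cite{Saito} when the singular set is a hypersurface, and by Finis and Lapid \cite{FL}, in an explicit domain, when the group and its generic stabilizer are reductive. The continuation in \cite{SS,S82} requires regularity.

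The series \eqref{intro} is the period of a degenerate Eisenstein series over $H$, once the terms outside $\Omega$ have been discarded. As Sato and Shintani do, we discard them by choosing a real section which vanishes off $\Omega$. Three things remain to be done.

First, the period must converge. I follow Saito in sorting rational points by the Galois cohomology of the component group of the stabilizer and comparing with Tamagawa measures (see also \cite{BR}). Purity of the branch locus removes the hypothesis on the singular set.

Secondly, the period must be given a meaning where it diverges. Regularized periods go back to \cite{Zagier,JLR}. I use the technique of cutting the Weyl chamber of $H$ by the weights of a representation and continuing the integral over each cone analytically. It was applied to theta series by Sakellaridis \cite{Sak}, and a fan of the same kind underlies Zydor's periods of automorphic forms \cite{Zydor}. Those constructions give invariant functionals only in the absence of critical exponents, and in a family of Eisenstein series an exponent can be critical for all $\lambda$. We will not need invariance, so we take a Laurent coefficient, which always exists.

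Thirdly, a functional equation calls for sections which vanish off the open orbit both before and after the intertwining operator is applied. On a vector space they come from constant coefficient operators and the $b$-function. Their substitutes here are translation operators built from the Casimir element, as in Vogan and Wallach \cite{VW}. The leading term of the resulting $b$-function is given by the moment map, and this is where linking enters.

\subsection{Outline of the paper}

Section \ref{secdef} defines the series and recalls what we need about Eisenstein series. Section \ref{secconv} proves convergence, for arbitrary $H$. Section \ref{seccont} constructs the regularized period and deduces the meromorphic continuation, with information on the poles. Section \ref{secfe} proves the functional equations. Section \ref{secex} contains the application to prehomogeneous vector spaces and the two counterexamples.

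\subsection{General notation}

\begin{itemize}
\item Algebraic groups are defined over $\Q$; number fields are covered by restriction of scalars. We write $X^*(L)$ for the $\Q$-characters of $L$, $L^\circ$ for its algebraic identity component, and $L^+$ for the identity component of $L(\R)$. We put $L(\Q)^+=L(\Q)\cap L^+$ and $[L]=L(\Q)\bs L(\A)$. Haar measures are right invariant.
\item For a parabolic $P=MN$ we put $\fa^*=X^*(M)\otimes\R$, and $2\rho\in\fa^*$ is the character $\det\Ad|_{\fn}$. The characters $p\mapsto|\chi(p)|$ of $P(\R)$ extend by linearity to characters $p\mapsto p^\lambda$, $\lambda\in\fa^*_\C$. The opposite parabolic is $\bar P=M\bar N$.
\item We identify $\fg$ with $\fg^*$ by the trace form $\langle\,,\rangle$ of a faithful representation. Then $\fa^*$ becomes the Lie algebra of the split centre $A_M$ of $M$. An element $\lambda\in\fa^*_\C$ is \emph{regular} if its centralizer is $M$.
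\item $K\subset G(\R)$ is a maximal compact subgroup adapted to $M$, and $K_f\subset G(\A_f)$ is any compact open subgroup.
\end{itemize}

\section{The Dirichlet series of an open orbit}\label{secdef}

\subsection{Relative invariants}\label{sshyp}

Throughout, $G$ is connected reductive, $P=MN$ is a proper parabolic subgroup, $H\subset G$ is a connected subgroup, and $Y=P\bs G$. We assume:
\begin{itemize}
\item[(H1)] $H$ has an open orbit $Y^\circ$ on $Y$. Its preimage in $G$ is denoted by $\Omega$.
\item[(H2)] $X^*(H_y^\circ)=0$ for every $y\in Y^\circ(\Q)$.
\item[(H3)] The restriction map $X^*(G)\to X^*(H)$ has finite cokernel.
\end{itemize}
By the theorem of Borel and Harish-Chandra, (H2) says exactly that the stabilizers have finite covolume. Condition (H3) is a normalization. It holds once $G$ and $P$ are multiplied by the largest split quotient torus of $H$, which adds variables to the series.

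Fix $g_0\in\Omega(\Q)$. By (H2), all $\chi$ in a subgroup of finite index of $X^*(M)$ are trivial on $P\cap g_0Hg_0^{-1}$. For those $\chi$, the formula $f_\chi(pg_0h)=\chi(p)$ defines an invertible regular function on $\Omega$. At each place $v$, the functions $|f_\chi|_v$ extend by linearity to functions $\theta_{\lambda,v}$ on $\Omega(\Q_v)$, for $\lambda\in\fa^*_\C$. We put $\theta_\lambda=\theta_{\lambda,\infty}$, so that $\theta_\lambda(pgh)=p^\lambda\theta_\lambda(g)$.

Let $D$ run over the geometric components of codimension one of $G\smallsetminus\Omega$. Let $s_D$ be the linear form on $\fa^*$ such that $s_D(\chi)$ is the order of the pole of $f_\chi$ along $D$. Put
\[
\sigma(\lambda)=\min_D s_D(\Re\lambda-\rho).
\]

\begin{lemma}\label{chi0}
There are a character $\chi_0$ and an integer $n_0>0$ with $s_D(\chi_0)=n_0$ for all $D$. If $s_D(\lambda)>0$ for all $D$, then $\lambda$ is strictly dominant.
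\end{lemma}

\begin{proof}
Since $\Pic G$ is finite, a positive multiple of $\sum D$ is the divisor of some $f\in\Q[G]$. Being invertible on $\Omega$, the function $f$ is an eigenfunction of the connected group $P\times H$. By (H3), a power of $f$ times a character of $G$ is $H$-invariant, and so is proportional to some $f_{-\chi_0}$.

If $s_D(\chi)\ge0$ for all $D$, then $f_{-\chi}$ is regular on $G$, so $\chi$ is dominant. Hence the rational cone $\{s_D\ge0\}$ lies in the dominant cone, and the open set $\{s_D>0\}$ lies in its interior.
\end{proof}

\subsection{Degenerate Eisenstein series}\label{sseis}

Let $I_P(\lambda)$ be the space of smooth functions on $G(\R)$ with $\phi(pg)=p^{\lambda+\rho}\phi(g)$ for $p\in P^+$. Let $\cF_P(\lambda)$ be the space of functions on $N(\A_f)\bs G(\A_f)/K_f$ with $\varphi(\gamma g)=\gamma^{-\lambda-\rho}\varphi(g)$ for $\gamma\in M(\Q)^+$. We identify the spaces $I_P(\lambda)$ for different $\lambda$ by restriction to $K$. We identify the spaces $\cF_P(\lambda)$ by restriction to representatives of the finite set $P(\Q)^+N(\A_f)\bs G(\A_f)/K_f$. Put
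\[
E(g;\phi,\varphi,\lambda)=\sum_{\gamma\in P(\Q)^+\bs G(\Q)}\phi(\gamma g_\infty)\varphi(\gamma g_f).
\]
This is an Eisenstein series induced from locally constant functions on $[M]$. For $K$-finite $\phi$ we use the following facts \cite{Langlands,MW,BL}.

\begin{itemize}
\item[(E1)] The series converges absolutely if $\Re\lambda-\rho$ is strictly dominant, and it continues meromorphically to $\fa^*_\C$. Near any point there is a holomorphic $q\not\equiv0$, equal to $1$ if the point is not a pole, such that $F_\lambda=q(\lambda)E(\cdot\,;\phi,\varphi,\lambda)$ is holomorphic and
\begin{equation}\label{umg}
|XF_\lambda(g)|\le C_X\|g\|^{r}\qquad(X\in U(\fg)),
\end{equation}
with $r$ independent of $X$, and with $r$ and $C_X$ independent of $\lambda$.
\item[(E2)] If $P'=MN'$ is another parabolic with Levi subgroup $M$, then
\[
E(g;\phi,\varphi,\lambda)=E'(g;\cM(\lambda)\phi,c(\lambda)\varphi,\lambda).
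\]
Here primes refer to $P'$. The operators $\cM(\lambda)$ and $c(\lambda)$ are the meromorphic continuations of the integrals of left translates over $(N'\cap\bar N)(\R)$ and $(N'\cap\bar N)(\A_f)$.
\end{itemize}
Moreover, $\cM(\lambda):I_P(\lambda)\to I_{P'}(\lambda)$ is a meromorphic family of continuous operators on all smooth vectors \cite{VW}. The infinitesimal character of $I_P(\lambda)$, and of $I_{P'}(\lambda)$, is $\Lambda_\lambda=\lambda+\rho_M$, where $\rho_M$ is the half-sum of the positive roots of $\fm_\C$.

\subsection{Definition of the series}\label{ssdef}

The connected components $\Omega_i$ of $\Omega(\R)$ are its $P^+\times H^+$-orbits. The \emph{local zeta integrals}
\[
J_i(\phi,\lambda)=\int_{K\cap\Omega_i}\phi(k)\,\theta_{\rho-\lambda}(k)\,dk
\]
converge for $\sigma(\lambda)\ge0$, where $\theta_{\rho-\lambda}$ is bounded on $K\cap\Omega$. They are $H^+$-invariant, because the integrand transforms by $p^{2\rho}$. By the theorem on complex powers \cite{BG,Atiyah}, they continue to meromorphic families of continuous functionals on $I_P(\lambda)$, with poles on real affine hyperplanes.

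Put $\Gamma_H=H(\Q)^+\cap K_f$. For $\gamma\in G(\Q)\cap\Omega_i$ put $H_\gamma=H^+\cap\gamma^{-1}P^+\gamma$, so that $H_\gamma\bs H^+\simeq P^+\bs\Omega_i$. Normalize the Haar measure of $H_\gamma$ so that the quotient measure is $\theta_{2\rho}(k)\,dk$. Let $\vv(\gamma)$ be the covolume of $\Gamma_H\cap H_\gamma$ in $H_\gamma$.

\begin{definition}
For $\varphi\in\cF_P(\lambda)$, set
\[
\xi_i(\varphi,\lambda)=\sum_{\gamma\in P(\Q)^+\bs(G(\Q)\cap\Omega_i)/\Gamma_H}\vv(\gamma)\,\varphi(\gamma)\,\theta_{\lambda+\rho}(\gamma).
\]
\end{definition}

Suppose that $\varphi$ is supported on the double coset of $1$, and that $\varphi(1)=1$. Strong approximation for $N$ then turns $\xi_i$ into \eqref{intro}, with $\Gamma=G(\Q)\cap K_f$ and $\Gamma_P=\Gamma\cap P^+$. Other rational base points of $G/H$ are handled by conjugating $H$.

Unfolding gives
\begin{equation}\label{unfold}
\int_{\Gamma_H\bs H^+}\ \sum_{\gamma\in P(\Q)^+\bs\Omega(\Q)}\phi(\gamma h)\varphi(\gamma)\,dh=\sum_i\xi_i(\varphi,\lambda)J_i(\phi,\lambda),
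\end{equation}
provided the left side converges absolutely. If $\phi$ vanishes off $\Omega(\R)$, the integrand is $E(h;\phi,\varphi,\lambda)$.

There are many such $\phi$. For a sufficiently ample line bundle on $Y$, there are rational sections $a_j$ whose common zero set is $Y\smallsetminus Y^\circ$. View them as regular functions on $G$. Let $\omega$ be the left $P^+$-invariant function on $G(\R)$ which equals $\sum a_j^2$ on $K$. It is smooth and $K$-finite, and it vanishes exactly off $\Omega(\R)$.

\section{Convergence}\label{secconv}

In this section $H$ need not be reductive.

\subsection{Statement, and an adelic majorant}

\begin{theorem}\label{conv}
There is a constant $C_0\ge0$ such that the left side of \eqref{unfold}, and the series $\xi_i(\varphi,\lambda)$, converge absolutely for $\sigma(\lambda)>C_0$.
\end{theorem}

The domain is non-empty by Lemma \ref{chi0}. The proof occupies the rest of this section. It is enough to treat the left side of \eqref{unfold}, for real $\lambda$; put $\sigma=\sigma(\lambda)$.

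Choose good maximal compact subgroups $K_v$, with $K_p=G(\Z_p)$ for almost all $p$. Let $\phi^0_v$ be the function on $G(\Q_v)$ equal to $1$ on $K_v$ which transforms under $P(\Q_v)$ as $\theta_{\lambda+\rho,v}$ does. Then $|\phi\otimes\varphi|\ll\prod_v\phi^0_v$. The quotient $\Phi_v=\phi^0_v/\theta_{\lambda+\rho,v}$ is a function on $Y^\circ(\Q_v)$; put $\Phi=\prod_v\Phi_v$. By the product formula it is enough to prove that
\begin{equation}\label{major}
\int_{[H]}\sum_{y\in Y^\circ(\Q)}\Phi(yh)\,dh<\infty.
\end{equation}

For a suitable $e>0$, the function $f_{2e\rho}$ is an $H$-invariant section of the $e$-th power of the canonical bundle of $Y^\circ$. It defines invariant measures $m_v$ on $Y^\circ(\Q_v)$, and
\[
\Phi_v\,dm_v=\theta_{\rho-\lambda,v}(k)\,d_vk\qquad(k\in K_v),
\]
where $d_vk$ is a $K_v$-invariant measure on $Y(\Q_v)$. For almost all $p$, it gives each residue disc the volume $p^{-\dim Y}$. In particular, $\Phi_v\,dm_v$ has finite mass if $\sigma\ge0$.

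Let $Y^1\subset Y$ be the complement of the images of the divisors $D$. It contains $Y^\circ$, and $Y^1\smallsetminus Y^\circ$ has codimension at least two. Write $\lambda-\rho=(\sigma/n_0)\chi_0+\sum c_j\chi_j$, where $c_j\ge0$ and the $\chi_j$ are fixed generators of the cone $\{s_D\ge0\}$. The functions $f_{-\chi_0},f_{-\chi_j}$ are regular on $G$ and invertible over $Y^1$, and $f_{-\chi_0}$ vanishes elsewhere. Hence, for $p$ outside a finite set of places $\Sigma\ni\infty$,
\begin{equation}\label{dens}
\theta_{\rho-\lambda,p}(k)=1\ \text{ over }Y^1(\Z_p),\qquad\theta_{\rho-\lambda,p}(k)\le p^{-\sigma/n_0}\ \text{ elsewhere}.
\end{equation}

\subsection{Passing to connected stabilizers}

Let $S$ be the stabilizer in $H$ of the point $Pg_0$, and let $\pi=S/S^\circ$. Then $Z=S^\circ\bs H\to Y^\circ$ is a $\pi$-torsor. By purity of the branch locus it extends to a $\pi$-torsor over $Y^1$. Enlarge $\Sigma$ so that this torsor, the groups $H$ and $S^\circ$, and their maximal toric quotients spread out smoothly over the $\Sigma$-integers, with connected fibres for the groups.

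For $\tau\in H^1(\Q,\pi)$ let $Z_\tau$ be the twist of $Z$. It is a homogeneous space of $H$ with connected stabilizers. A point of $Y^\circ$ over $\Q$ or $\Q_v$ lifts to $Z_\tau$ exactly when the fibre of $Z$ over it has class $\tau$. So the images of the sets $Z_\tau(\Q)$ cover $Y^\circ(\Q)$. We only consider those $\tau$ for which $Z_\tau(\Q)\ne\emptyset$.

For $z\in Z_\tau(\Q)$, the module of geometric characters of $H_z$ is the twist $X_\tau$ of that of $S^\circ$. By (H2) it has no Galois invariants, so its Artin $L$-function is finite at $1$. The Galois group acts on it through a quotient of bounded order. Let $X_H$ be the module of geometric characters of $H$. We pull back $\Phi_v$ and $m_v$ to $Z_\tau$, and put $L_\infty=1$.

\begin{lemma}\label{tam}
Uniformly in $\tau$,
\[
\int_{[H]}\sum_{z\in Z_\tau(\Q)}\Phi(zh)\,dh\ll L(1,X_\tau)\prod_v\frac{L_v(1,X_H)}{L_v(1,X_\tau)}\int_{Z_\tau(\Q_v)}\Phi_v\,dm_v.
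\]
\end{lemma}

\begin{proof}
Use Tamagawa measures on $H$ and on the groups $H_z$. By Lang's theorem the orbit $zH(\A)\simeq H_z(\A)\bs H(\A)$ is open in $Z_\tau(\A)$. By the product formula, its quotient measure is the restriction of the measure on the right side of the lemma, up to a constant depending only on $H$. The left side is
\[
\sum_{z\in Z_\tau(\Q)/H(\Q)}\Tam(H_z)\int_{zH(\A)}\Phi,
\]
where $\Tam$ is the Tamagawa number. So it is enough to bound the sum of the $\Tam(H_z)$ over the rational orbits in one adelic orbit.

Suppose that there are $n$ such orbits. For each of them, they all inject into the set $\ker^1(H_z)$ of locally trivial classes in $H^1(\Q,H_z)$. For a connected linear group one has
\[
\Tam(H_z)=|\Pic H_z|/|{\ker^1(H_z)}|
\]
by \cite[Th\'eor\`eme 10.1]{Sansuc} and \cite{Kottwitz,Chernousov}. Hence $\Tam(H_z)\le|\Pic H_z|/n$. Finally, $|\Pic H_z|\le|H^1(\Q,X_\tau)|\cdot|\Pic S^\circ_{\bar\Q}|$, which is bounded.
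\end{proof}

\subsection{The local factors}

Let $r(\tau)$ be the product of the primes outside $\Sigma$ at which $\tau$ ramifies. Assume that $\sigma\ge2n_0$. The maps $Z_\tau(\Q_v)\to Y^\circ(\Q_v)$ have fibres of bounded size, so the factors of Lemma \ref{tam} at $v\in\Sigma$ are bounded.

Suppose that $p\mid r(\tau)$. The fibre of the extended torsor over a point of $Y^1(\Z_p)$ is unramified, so no such point lifts to $Z_\tau(\Q_p)$. By \eqref{dens}, the factor at $p$ is $O(p^{-\sigma/n_0})$.

Suppose that $p\notin\Sigma$ and $p\nmid r(\tau)$. Then $Z_\tau$ has a model which is finite \'etale over $Y^\circ_{\Z_p}$. The set $Y^1(\Z_p)\smallsetminus Y^\circ(\Z_p)$ has volume $O(p^{-2})$. By \eqref{dens},
\[
\int_{Z_\tau(\Q_p)}\Phi_p\,dm_p=p^{-\dim Y}|Z_\tau(\F_p)|+O(p^{-2}).
\]
By Lang's theorem, $|Z_\tau(\F_p)|=|H(\F_p)|/|S'(\F_p)|$, where $S'$ is a form of $S^\circ_{\F_p}$ with character module $X_\tau$. A connected group $Q$ over $\F_p$ of bounded dimension, with character module $X_Q$, satisfies
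\[
p^{-\dim Q}|Q(\F_p)|=L_p(1,X_Q)^{-1}(1+O(p^{-2})).
\]
Therefore the factor at $p$ is $1+O(p^{-2})$, uniformly in $\tau$.

The group $\pi$, the class $\tau$ and the module $X_\tau$ all split over a Galois field of bounded degree, unramified outside $\Sigma$ and $r(\tau)$. Its discriminant is at most polynomial in $r(\tau)$. This has two consequences.
\begin{itemize}
\item There are polynomially many fields of bounded degree and discriminant at most $X$ \cite{Schmidt}, and each splits boundedly many classes. So the number of $\tau$ with $r(\tau)\le R$ is at most polynomial in $R$.
\item By Artin induction, a bounded power of $L(1,X_\tau)$ is a product of bounded integral powers of residues of zeta functions of subfields. In bounded degree, the residue for a field of discriminant $d$ is $\gg|d|^{-1/2}$ and $\ll|d|$. So $L(1,X_\tau)$ is at most polynomial in $r(\tau)$.
\end{itemize}
Thus \eqref{major} is $\ll\sum_\tau r(\tau)^{C-\sigma/n_0}$ with $C$ independent of $\lambda$, and this converges for large $\sigma$. Theorem \ref{conv} is proved. \qed

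\section{Regularized periods and meromorphic continuation}\label{seccont}

In this section and the next, $H$ is reductive.

\subsection{Decomposition into cones}

By a \emph{cone datum} we mean the following.
\begin{itemize}
\item A parabolic subgroup $Q\subset H$, with unipotent radical $N_Q$ and split component $A_Q$.
\item A rational basis $e_1,\dots,e_l$ of the Lie algebra of $A_Q$. No weight of $A_Q$ on $\fg$ may take values of opposite signs on the $e_i$, and the weights on $\fn_Q$ must be non-negative on them.
\item A finite positive measure $\nu$ of compact support on $N_Q(\A)\times H(\A)$.
\end{itemize}
We write $e^x=\exp(\sum x_ie_i)\in A_Q(\R)$ and $a_i=2\rho_Q(e_i)$.

\begin{lemma}\label{cones}
There is a finite set of cone data such that
\begin{equation}\label{coneint}
\int_{\Gamma_H\bs H^+}F=\sum_{\rm data}\ \iint_{x\in\R_{\ge0}^l}F(ue^xh)\,e^{-\sum a_ix_i}\,dx\,d\nu(u,h)
\end{equation}
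for every measurable $F\ge0$ on $[H]$ which is right invariant under $K_f\cap H(\A_f)$.
\end{lemma}

\begin{proof}
The left side is a constant times $\int_{[H]}wF$, where $w$ is the characteristic function of the image of $H^+\times(K_f\cap H(\A_f))$. Arthur's partition \cite[Lemma 6.4]{Arthur} writes $[H]$ as a disjoint union, over the standard parabolics $Q$, of subsets of $Q(\Q)\bs H(\A)$. In Iwasawa coordinates, each subset is the product of a compact set with a translate of the positive chamber of $A_Q$. This gives \eqref{coneint} with chambers in place of simplicial cones. The function $w$ is right $H^+$-invariant and $H^+$ is normal in $H(\A)$, so $w(ue^xh)=w(uh)$ can be absorbed into $\nu$. It remains to subdivide each chamber by the weights of $A_Q$ on $\fg$, and then into rational simplicial cones.
\end{proof}

For a function $F$ of moderate growth on $[G]/K_f$, let $\cR_t(F)$ be the right side of \eqref{coneint} with every $a_i$ replaced by $a_i+t$. It converges for $\Re t\gg0$.

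\subsection{The regularized period}

\begin{proposition}\label{reg}
There is a polynomial $\Delta(\lambda,t)$, which is a product of factors $t-\ell(\lambda)$ with $\ell$ real and affine-linear, with the following property. Let $F_\lambda$, $\lambda\in\mathcal U$, be a holomorphic family of smooth functions on $[G]/K_f$, with infinitesimal character $\Lambda_\lambda$, satisfying \eqref{umg}. Then $\Delta(\lambda,t)\cR_t(F_\lambda)$ extends holomorphically to $\mathcal U\times\C$.
\end{proposition}

\begin{proof}
Fix a cone datum and put $f(x)=F_\lambda(ue^xh)$. All estimates will be uniform for $(u,h)$ in the support of $\nu$, and locally uniform in $\lambda$.

Let $R_i=L_iU_i$ be the parabolic subgroup of $G$ whose Lie algebra is the sum of the non-negative eigenspaces of $e_i$. It may be equal to $G$. It contains $N_Q$, and $e_i$ is central in the Lie algebra of $L_i$. Let $F_{\lambda,i}$ be the constant term of $F_\lambda$ along $U_i$, and put $f_i(x)=F_{\lambda,i}(ue^xh)$.

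\emph{The function $f_i$ satisfies a differential equation.} Conjugate $\Lambda_\lambda$ into a Cartan subalgebra containing $e_i$, and put
\[
p_i(z)=\prod_{w\in W}\bigl(z-\langle w\Lambda_\lambda+\rho_{R_i},e_i\rangle\bigr),
\]
where $W$ is the absolute Weyl group of $G$. The centre of $U(\fg)$ acts on constant terms through the Harish-Chandra homomorphism to the centre of the enveloping algebra of $L_i$. So $p_i(d/ds)$ annihilates $s\mapsto F_{\lambda,i}(e^{se_i}g)$ for every $g$. Since $u\in R_i(\A)$ commutes with $e^{se_i}$ modulo $U_i(\A)$, we get
\begin{equation}\label{ode}
p_i(\partial_i)f_i=0.
\end{equation}

\emph{The function $f_i$ approximates $f$.} There is a constant $C$ such that, for all multi-indices $\alpha$ and all $B>0$,
\begin{equation}\label{approx}
|\partial^\alpha(f-f_i)(x)|\ll_{\alpha,B}e^{C|x|-Bx_i}\qquad(x\in\R^l_{\ge0}).
\end{equation}
This is the usual estimate \cite[I.2.10]{MW}; here is the argument. Differentiation in $x_j$ replaces $F_\lambda$ by its derivative along $\Ad(h_\infty)^{-1}e_j$, so we may assume that $\alpha=0$. Put $g=ue^xh$. The finite part of $g$ stays in a compact set, so $n\mapsto F_\lambda(ng)$ is a function $\psi$ on a fixed compact connected quotient of $U_i(\R)$. Its mean is $f_i(x)$.

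Let $Z_1,Z_2,\dots$ be a basis of $\mathfrak u_i$. On that quotient, the distance of a function from its mean is bounded by a constant times the supremum of its derivatives along the $Z_j$. Those derivatives have mean zero, so we can iterate:
\[
\sup|\psi-f_i(x)|\ll_k\max\sup|Z_{j_1}\cdots Z_{j_k}\psi|\qquad(k\ge1).
\]
Differentiating $\psi$ along $Z_j$ amounts to differentiating $F_\lambda$ along $\Ad(g_\infty)^{-1}Z_j$. The weights of $A_Q$ on $\mathfrak u_i$ are positive on $e_i$, hence non-negative on every $e_j$. Also, $\Ad(u_\infty)$ preserves $\mathfrak u_i$. Therefore $\Ad(g_\infty)^{-1}Z_j=O(e^{-\delta x_i})$ for some $\delta>0$, and \eqref{umg} gives \eqref{approx}.

\emph{Integration by parts.} Put $s_i=a_i+t$ and $q_i(s,z)=(p_i(s)-p_i(z))/(s-z)$. For $\Re t\gg0$,
\begin{multline*}
\prod_ip_i(s_i)\int_{\R^l_{\ge0}}f(x)e^{-s\cdot x}\,dx\\
=\sum_{I\subset\{1,\dots,l\}}\int_{\R^I_{\ge0}}\Bigl(\prod_{i\in I}p_i(\partial_i)\prod_{j\notin I}q_j(s_j,\partial_j)f\Bigr)(x)\,e^{-s\cdot x}\,dx,
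\end{multline*}
where $x_j=0$ for $j\notin I$. At a point $x\in\R^I_{\ge0}$, choose $i\in I$ with $x_i$ maximal. By \eqref{ode} we may replace $f$ by $f-f_i$ in the integrand. By \eqref{approx} it then decays faster than any exponential in $|x|$. So the right side is holomorphic on $\mathcal U\times\C$. Integrate it against $\nu$, and let $\Delta$ be the product of all the $p_i(a_i+t)$.
\end{proof}

\begin{definition}
For $F$ as in the proposition, the \emph{regularized period} $\cR(F)$ is the constant term of the Laurent expansion of $\cR_t(F)$ at $t=0$.
\end{definition}

For fixed $\lambda$ this is a linear functional of $F$. If $F$ is integrable over $\Gamma_H\bs H^+$, then $\cR_t(F)$ converges for $\Re t\ge0$ and tends to $\int F$ as $t\downarrow0$. Hence $\cR(F)=\int F$ in that case.

Write $\Delta=t^b\Delta_0$ with $\Delta_0(\lambda,0)\not\equiv0$. Off the finitely many hyperplanes $\Delta_0(\lambda,0)=0$,
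\[
\cR(F_\lambda)=\frac1{b!}\,\partial_t^b\Bigl(\frac{\Delta\,\cR_t(F_\lambda)}{\Delta_0}\Bigr)\Big|_{t=0}.
\]
The right side is meromorphic in $\lambda$, with poles only on those hyperplanes. By (E1), $\cR(E(\phi,\varphi,\lambda))$ therefore defines a meromorphic function on $\fa^*_\C$ for every $K$-finite $\phi$.

\subsection{Meromorphic continuation}

\begin{theorem}\label{cont}
The series $\xi_i(\varphi,\lambda)$ continue meromorphically to $\fa^*_\C$. Their poles lie on the hyperplanes $\Delta_0(\lambda,0)=0$ and on the poles of the Eisenstein series $E(\phi,\varphi,\lambda)$. For every $K$-finite $\phi$ which vanishes off $\Omega(\R)$,
\begin{equation}\label{period}
\cR(E(\phi,\varphi,\lambda))=\sum_i\xi_i(\varphi,\lambda)J_i(\phi,\lambda).
\end{equation}
\end{theorem}

\begin{proof}
For $\sigma(\lambda)>C_0$, the identity \eqref{period} follows from Lemma \ref{chi0}, Theorem \ref{conv} and \eqref{unfold}.

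Fix any $\lambda_0$. By the Nullstellensatz, a power of $\omega$ is $O(|f_{-\chi_0}|)$ on $K$. So for large $k$ the function $\omega^k\theta_{\rho-\lambda}$ is bounded on $K\cap\Omega$, for $\lambda$ in an open convex set which contains $\lambda_0$ and meets the domain of convergence. On that set, $J_i(\omega^k\psi,\lambda)$ is given by its convergent integral.

The restrictions of $\omega^k\theta_{\rho-\lambda_0}$ to the sets $K\cap\Omega_i$ are non-zero and have disjoint supports, and $K$-finite functions are dense. So there are $K$-finite $\psi_j$ with $J_i(\omega^k\psi_j,\lambda_0)=\delta_{ij}$. Apply \eqref{period} to the sections $\omega^k\psi_j$ and invert the meromorphic matrix $(J_i(\omega^k\psi_j,\lambda))$. This continues the $\xi_i$ to $\fa_\C^*$. The inverse matrix is holomorphic at $\lambda_0$, which gives the statement about poles. Finally, \eqref{period} extends to all $\lambda$ by the identity theorem.
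\end{proof}

\section{Functional equations}\label{secfe}

\subsection{Linked parabolics}

For $g\in\Omega$, let $\eta_\chi(g)\in\fg^*=\fg$ be the functional $X\mapsto(Xf_\chi)(g)/f_\chi(g)$, where $X$ acts by right differentiation. Extend this linearly to $\eta_\lambda(g)$. At real points, $X\theta_\lambda=\eta_\lambda(X)\theta_\lambda$. The equivariance of $f_\chi$ gives
\[
\eta_\lambda(g)\in\fh^\perp\cap\Ad(g)^{-1}(\lambda+\fn).
\]
This intersection has only one point, because $\fh+\Ad(g)^{-1}\fp=\fg$.

For regular $\lambda$, the map $n\mapsto\Ad(n)^{-1}\lambda$ is an isomorphism $N\to\lambda+\fn$. Hence there is a unique element $\varpi_\lambda(g)\in Ng$ with
\[
\Ad(\varpi_\lambda(g))^{-1}\lambda\perp\fh,
\]
and this vector is $\eta_\lambda(g)$. The map $(\lambda,g)\mapsto\varpi_\lambda(g)$ is a morphism over $\Q$. It satisfies $\varpi_\lambda(mngh)=m\,\varpi_\lambda(g)\,h$ for $m\in M$, $n\in N$, $h\in H$.

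Let $P'=MN'$ be another parabolic with Levi subgroup $M$. Recall that it is \emph{linked} to $P$ if, for some regular $\lambda$ and some $g\in G(\C)$, we have $\Ad(g)^{-1}\lambda\perp\fh$ and both $PgH$ and $P'gH$ are open. In that case we write $\Omega'=P'gH$.

\begin{lemma}\label{link}
Suppose that $P'$ is linked to $P$. Then $\varpi_\lambda(\Omega)\subset\Omega'$ for all $\lambda$ in a non-empty Zariski open set, and $(G,H,P')$ satisfies {\rm(H1)--(H3)}.
\end{lemma}

\begin{proof}
For the pair $(\lambda,g)$ of the definition we have $\varpi_\lambda(g)=g$, so $\varpi_\lambda(\Omega)=MgH\subset\Omega'$. By equivariance this inclusion is equivalent to $\varpi_\lambda(g_0)\in\Omega'$, which is an open condition on $\lambda$.

Take a rational such $\lambda$ and put $g_1=\varpi_\lambda(g_0)$. The stabilizer of $Pg_1$ in $H$ preserves $\fh^\perp$ and $\Ad(g_1)^{-1}(\lambda+\fn)$. So it fixes their only common point $\Ad(g_1)^{-1}\lambda$, and therefore equals $H\cap g_1^{-1}Mg_1$. The same argument applies to $P'g_1$. Thus the two open orbits are isomorphic $H$-varieties over $\Q$, which gives (H2). The other two conditions are clear.
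\end{proof}

\begin{proposition}
If the stabilizers of points of $Y^\circ$ are reductive, then $\bar P$ is linked to $P$. If $H=(G^\vartheta)^\circ$ for an involution $\vartheta$, then every $P'$ with Levi subgroup $M$ is linked to $P$.
\end{proposition}

\begin{proof}
We work over $\C$, where we are free to conjugate $H$.

For the first statement we argue as Kempf and Ness do \cite{KN}. We may assume that $H$ is stable under a Cartan involution $\varsigma$ of $G(\C)$ which preserves $M$ and interchanges $P$ and $\bar P$. Let $K_c$ be its group of fixed points, and let $k\in K_c$ maximize $|f_{-\chi_0}|$. By Matsushima's criterion $Y^\circ$ is affine, so $\Omega$ is the non-vanishing locus of $f_{-\chi_0}$, and $k\in\Omega$.

The functional $\ell=\Ad(k)\eta_{\chi_0}(k)$ agrees with $\chi_0$ on $\fp$, and $\Re\ell$ vanishes on the Lie algebra of $K_c$. Apply this to $Z+\varsigma Z$, for all $Z\in\bar\fn$. It follows that $\ell$ vanishes on $\bar\fn$, so $\ell=\chi_0$. Thus $\Ad(k)^{-1}\chi_0\perp\fh$, and $\chi_0$ is regular by Lemma \ref{chi0}. Finally, $\bar PkH=\varsigma(PkH)$ is open.

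For the second statement, take a real $\lambda$ which lies in no proper rational subspace of $\fa^*$. It is regular, and we may assume that $\varpi_\lambda(g_0)=1$. Then $\vartheta\lambda=-\lambda$ in $\fg^*$, so $\vartheta$ preserves $M$. It acts on the geometric characters of $M$ by a rational matrix, so it equals $-1$ on all of $\fa^*$. Hence $\vartheta P'=\bar P'$ for every $P'$. Since $Z+\vartheta Z\in\fh$ for $Z\in\bar\fn'$, we get $\fp'+\fh=\fg$.
\end{proof}

\subsection{Translation operators}

Fix $P'$ linked to $P$. For $\chi\in X^*(M)$, let $V$ be the space of regular functions on $G$ with $a(p'g)=\chi(p')a(g)$ for $p'\in P'$. Choose $\chi$ so that $V$ contains real functions whose common zero set is $G\smallsetminus\Omega'$.

Under right translation $V$ is irreducible. The functional $\ev(a)=a(1)$ is a $P'$-eigenvector which generates $V^*$ under $\bar\fn'$. Hence the weight $\chi$ of $A_M$ has multiplicity one in $V$, and $\ev$ kills all other weight spaces.

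Choose a composition series $V=V^0\supset V^1\supset\cdots$ for the action of $\fp$, the Lie algebra of $P$. Let $\nu_l$ be the weight of $A_M$ on $V^l/V^{l+1}$, and let $d$ be the index with $\nu_d=\chi$. The restriction of $\ev$ to $V^d$ is then a $P$-eigenfunctional with character $\chi$.

The map $\phi\otimes a\mapsto\Psi$, where $\Psi(g)=\phi(g)\,g\cdot a$, identifies $I_P(\lambda)\otimes V$ with the space of $V$-valued functions satisfying $\Psi(pg)=p^{\lambda+\rho}\,p\cdot\Psi(g)$. This space is filtered by the subspaces of functions with values in $V^l$. On the $l$-th graded piece the Casimir element $\mathcal C$ acts by a scalar
\[
\kappa_l(\lambda)=\langle\lambda,\lambda\rangle+2\langle\lambda,\nu_l\rangle+\text{const}.
\]
So $\Pi_\lambda=\prod_{l<d}(\mathcal C-\kappa_l(\lambda))$ maps every $\Psi$ to a function with values in $V^d$. For $a\in V$ we may therefore define
\[
D_{\lambda,a}:I_P(\lambda)\to I_P(\lambda+\chi),\qquad D_{\lambda,a}\phi=\ev\circ\,\Pi_\lambda(\phi\otimes a).
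\]

Let $(X_j)$ and $(X^j)$ be dual bases of $\fg$. Since $\mathcal C$ acts on $I_P(\lambda)$ by $\langle\lambda,\lambda\rangle+\text{const}$, we have
\begin{equation}\label{cas}
\mathcal C-\kappa_l(\lambda)=2\sum_jX_j\otimes X^j-2\langle\lambda,\nu_l\rangle+\text{const}\qquad\text{on }I_P(\lambda)\otimes V.
\end{equation}
Hence $D_{\lambda,a}$ is a differential operator of order at most $d$, polynomial in $\lambda$. It sends a $K$-finite $\phi$ into a finite set of $K$-types which is independent of $\lambda$.

\begin{lemma}\label{shift}
For a polynomial $\kappa(\lambda)$ we have
\[
\cM(\lambda+\chi)D_{\lambda,a}\phi=\kappa(\lambda)\,a\cdot\cM(\lambda)\phi.
\]
\end{lemma}

\begin{proof}
We may assume that $\Re\lambda$ is very dominant. Put
\[
\mathcal A\Psi(g)=\int_{(N'\cap\bar N)(\R)}\ev(\Psi(ng))\,dn.
\]
Since $a(ng)=a(g)$, we have $\mathcal A(\phi\otimes a)=a\cdot\cM(\lambda)\phi$. So $\mathcal A$ is an equivariant map to $I_{P'}(\lambda+\chi)$, on which $\mathcal C$ acts by $\kappa_d(\lambda)$. On the other hand, if $\Psi$ has values in $V^d$, then $\mathcal A\Psi=\cM(\lambda+\chi)(\ev\circ\Psi)$. Apply both remarks to $\Psi=\Pi_\lambda(\phi\otimes a)$. The lemma follows, with $\kappa=\prod_{l<d}(\kappa_d-\kappa_l)$.
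\end{proof}

The next lemma plays the role of the non-vanishing of the $b$-function.

\begin{lemma}\label{bfun}
For each $i$ there are $a\in V$ vanishing off $\Omega'$ and $u\in C_c^\infty(P^+\bs\Omega_i)$ such that
\[
b(\lambda)=J_i\bigl(D_{\lambda,a}(\theta_{\lambda+\rho}u),\lambda+\chi\bigr)
\]
is a non-zero polynomial.
\end{lemma}

\begin{proof}
Let $w$ be a $V$-valued function on $P^+\bs\Omega_i$. By \eqref{cas}, the operator $\mathcal C-\kappa_l(\lambda)$ sends $\theta_{\lambda+\rho}w$ to $\theta_{\lambda+\rho}$ times
\[
2\bigl(\eta_\lambda(g)-\langle\lambda,\nu_l\rangle\bigr)w+(\text{an operator independent of }\lambda)\,w.
\]
Put $T_\lambda(\eta)=\prod_{l<d}2(\eta-\langle\lambda,\nu_l\rangle)\in\operatorname{End}V$ for $\eta\in\fg$. Then $D_{\lambda,a}(\theta_{\lambda+\rho}u)/\theta_{\lambda+\rho}$ is a polynomial in $\lambda$ of degree at most $d$. Its homogeneous part of degree $d$ is
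\[
u(g)\ev\bigl(g\,T_\lambda(\eta_\lambda(g))\,a\bigr).
\]

Let $\lambda$ be real and regular, and write $\varpi_\lambda(g)=ng$. Since $\eta_\lambda(g)=\Ad(ng)^{-1}\lambda$,
\[
g\,T_\lambda(\eta_\lambda(g))\,a=n^{-1}\,T_\lambda(\lambda)\,ng\cdot a.
\]
The operator $T_\lambda(\lambda)$ kills the weights $\nu_l$ with $l<d$, so its image lies in $V^d$. There $\ev$ is $N$-invariant. On the weight $\chi$, the operator acts by $\tilde\kappa(\lambda)=\prod_{l<d}2\langle\lambda,\chi-\nu_l\rangle$, which is a non-zero polynomial because $\nu_l\ne\chi$. Thus $b$ is a polynomial, and its part of degree $d$ is
\[
\tilde\kappa(\lambda)\int_{K\cap\Omega_i}u(k)\,a(\varpi_\lambda(k))\,\theta_{2\rho-\chi}(k)\,dk.
\]

By Lemma \ref{link}, there is a real regular $\lambda$ with $\tilde\kappa(\lambda)\ne0$ and $\varpi_\lambda(\Omega)\subset\Omega'$. Pick $k_1\in K\cap\Omega_i$, and a real $a$ which vanishes off $\Omega'$ but not at $\varpi_\lambda(k_1)$. If $u\ge0$ is non-zero and supported near $k_1$, the integral is non-zero.
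\end{proof}

\subsection{The functional equation}

By Lemma \ref{link}, the results of Section \ref{seccont} apply to $P'$. We denote its objects by $\Omega'_j$, $J'_j$, $\xi'_j$, and we use the same functional $\cR$ for both parabolics.

The map $u\mapsto J'_j(\cM(\lambda)(\theta_{\lambda+\rho}u),\lambda)$ is an $H^+$-invariant distribution on the homogeneous space $P^+\bs\Omega_i$. It is therefore a multiple of the invariant measure. This defines meromorphic functions $\beta_{ij}$ such that
\begin{equation}\label{beta}
J'_j(\cM(\lambda)\phi,\lambda)=\beta_{ij}(\lambda)J_i(\phi,\lambda)
\end{equation}
for all $\phi$ with compact support in $P^+\bs\Omega_i$. They do not depend on $K_f$ or $\varphi$.

\begin{theorem}\label{fe}
If $P'$ is linked to $P$, then for all $i$ and $\varphi$,
\[
\xi_i(\varphi,\lambda)=\sum_j\beta_{ij}(\lambda)\,\xi'_j(c(\lambda)\varphi,\lambda).
\]
\end{theorem}

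\begin{proof}
Fix $i$, and take $a$ and $u$ as in Lemma \ref{bfun}. For a $K$-finite $\psi$, put
\[
\phi_\lambda=D_{\lambda-\chi,a}(\omega^{d+1}\psi)\in I_P(\lambda).
\]
The operator has order at most $d$, so $\phi_\lambda$ vanishes off $\Omega(\R)$. By Lemma \ref{shift}, $\cM(\lambda)\phi_\lambda$ is a multiple of $a$, so it vanishes off $\Omega'(\R)$. Both families lie in finite-dimensional spaces of $K$-finite vectors. Each is therefore a combination, with meromorphic coefficients, of fixed vectors with the same vanishing property.

Apply $\cR$ to the identity (E2), and use \eqref{period} on both sides. We obtain
\begin{equation}\label{both}
\sum_k\xi_k(\varphi,\lambda)J_k(\phi_\lambda,\lambda)=\sum_j\xi'_j(c(\lambda)\varphi,\lambda)J'_j(\cM(\lambda)\phi_\lambda,\lambda).
\end{equation}

Now fix $\lambda$ outside the poles of $\cM$, $c$, the $J_k$, the $J'_j$ and the Dirichlet series, and such that $b(\lambda-\chi)\ne0$. The excluded set is a countable union of hypersurfaces, independent of $\psi$. Both sides of \eqref{both} are continuous in $\psi$, so \eqref{both} holds for every smooth $\psi$. Choose $\psi$ with $\omega^{d+1}\psi=\theta_{\lambda-\chi+\rho}u$. Then $\phi_\lambda$ has compact support in $P^+\bs\Omega_i$, and $J_i(\phi_\lambda,\lambda)=b(\lambda-\chi)\neq0$. Insert \eqref{beta} into \eqref{both} and divide by this number. The theorem follows for a dense set of $\lambda$, hence identically.
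\end{proof}

If $P'=w^{-1}Pw$ with $w\in G(\Q)$ normalizing $M$, left translation by $w$ turns the $\xi'_j$ into series for $P$ at $w\lambda$. The theorem is then a functional equation under $\lambda\mapsto w\lambda$.

\section{Examples and counterexamples}\label{secex}

\subsection{Prehomogeneous vector spaces}

Let a connected group $L$ act linearly on $V$ with an open orbit $V^\circ$. Let $f_1,\dots,f_r$ be the irreducible relative invariants over $\Q$, and assume that $r\ge1$. Assume also that $X^*(L_w^\circ)=0$ for all $w\in V^\circ(\Q)$. The zeta functions of $(L,V)$ are the sums
\[
\sum_w\vv(w)\prod_j|f_j(w)|^{-s_j}
\]
over the arithmetic orbits of lattice points in a connected component of $V^\circ(\R)$.

\begin{corollary}
These zeta functions converge if all $\Re s_j$ are large. If $L$ is reductive, they continue meromorphically to $\C^r$, whether or not $(L,V)$ is regular.
\end{corollary}

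\begin{proof}
A finite kernel is harmless, and an infinite one can be divided out, so assume that $L\subset\GL(V)$. Let $H$ be the identity component of the kernel of the character of $f_1$. It contains a subgroup of finite index of every arithmetic subgroup of $L$. Its orbits on $V^\circ$ are open in the level sets of $f_1$. So $\mathbb P(V^\circ)$ is an open $H$-orbit in $\mathbb P(V)$, with connected stabilizers $L_w^\circ$.

Take $G=\GL(V)\times T$, where $T$ is the largest split quotient torus of $H$, and let $P$ be the stabilizer of a line. Then (H1)--(H3) hold. Choose $K_f$ to be the stabilizer of the lattice times the maximal compact subgroup of $T(\A_f)$. The series \eqref{intro} is then proportional to the sum over primitive lattice vectors. The full sum is $\zeta(\sum s_j\deg f_j)$ times the primitive one. Now apply Theorems \ref{conv} and \ref{cont}. (If $\dim V=1$, so that $P=G$, the zeta function is Riemann's.)
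\end{proof}

\subsection{An unlinked pair}

Let $G=\SL_3$, let $H=\SL_2$ be its upper left block, let $P$ be the upper triangular Borel subgroup, and let $K_f=\SL_3(\hat\Z)$. The stabilizers are trivial and $\cF_P(\lambda)$ is a line.

The last row of $\gamma\in\SL_3(\Z)$ and the first column of $\gamma^{-1}$ are orthogonal primitive vectors $(v,a)$ and $(v^*,b)$, with $v,v^*\in\Z^2$. The relative invariants are $a$ and $b$. The integral pairs with $v\cdot v^*=-ab\ne0$ form $\sigma_1(|ab|)$ orbits under $\SL_2(\Z)$, where $\sigma_1$ is the sum of divisors. Moreover,
\[
\sum_{a,b\ge1}\frac{\sigma_1(ab)}{a^sb^t}=\frac{\zeta(s)\zeta(s-1)\zeta(t)\zeta(t-1)}{\zeta(s+t-1)}.
\]
To impose primitivity we divide by $\zeta(s)\zeta(t)$. In the coordinates $\lambda_1=s-1$, $\lambda_2=t-1$ given by the simple coroots, every $\xi_i$ is therefore proportional to
\[
\xi(\lambda)=\frac{\zeta(\lambda_1)\zeta(\lambda_2)}{\zeta(\lambda_1+\lambda_2+1)}.
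\]

For the first simple reflection $w$ we have $w\lambda=(-\lambda_1,\lambda_1+\lambda_2)$ and $c(\lambda)=\zeta(\lambda_1)/\zeta(\lambda_1+1)$. Hence
\[
\frac{\xi(\lambda)}{c(\lambda)\xi(w\lambda)}=\frac{\zeta(\lambda_1+1)}{\zeta(-\lambda_1)}\cdot\frac{\zeta(\lambda_2)\zeta(\lambda_2+1)}{\zeta(\lambda_1+\lambda_2)\zeta(\lambda_1+\lambda_2+1)}.
\]
This has poles where $\lambda_1+\lambda_2$ is a non-real zero of $\zeta$. The functions \eqref{beta} have poles only on real hyperplanes. So the conclusion of Theorem \ref{fe} is false for $P'=w^{-1}Pw$, although $H$ has an open orbit on $P'\bs G$.

\subsection{A non-reductive subgroup}

On $\Q^7$, with coordinates $x$ and $u_j,v_j,y_j$ for $j=1,2$, consider the transformations which fix $x$ and act by
\[
(u_j,v_j,y_j)\mapsto\bigl(u_j+a_jx,\ t_j(v_j+b_jx),\ t_j(y_j+a_jv_j+b_ju_j+a_jb_jx)\bigr).
\]
They form a connected solvable group $H$ of dimension six, which multiplies $q_j=xy_j-u_jv_j$ by $t_j$. It acts simply transitively on $\{xq_1q_2\ne0\}\subset\mathbb P^6$. Embed it in $G=\GL_7\times\mathbb G_m^2$ using $(t_1,t_2)$, let $P$ be the stabilizer of a line, and let $K_f=G(\hat\Z)$. Then (H1)--(H3) hold.

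\begin{proposition}
The series of the component $x,q_1,q_2>0$ has no meromorphic continuation to $\fa^*_\C$.
\end{proposition}

\begin{proof}
The series is proportional to the sum of $x^{-s_0}q_1^{-s_1}q_2^{-s_2}$ over the $\Gamma_H$-orbits of primitive integral vectors in this component. Multiplication by $\zeta(s_0+2s_1+2s_2)$ removes the condition of primitivity.

The orbits with $x=n$ are parametrized by $u_j,v_j$ modulo $n$ and by integers $q_j\equiv-u_jv_j\pmod n$. The congruence $uv\equiv-q\pmod n$ has $\sum_{e\mid(n,q)}e\,\phi(n/e)$ solutions, where $\phi$ is now Euler's function. So the full sum is
\[
\zeta(s_1)\zeta(s_2)\sum_{n\ge1}\frac{\alpha_{s_1}(n)\alpha_{s_2}(n)}{n^{s_0}},\qquad\alpha_s(n)=\sum_{e\mid n}e^{1-s}\phi(n/e).
\]
It converges for $\Re s_0>3$ and $\Re s_1,\Re s_2>1$. If it were meromorphic on $\C^3$, its restriction to the line $s_1=s_2=2$ would be meromorphic on $\C$. We have $\alpha_2(p^k)=(p^{k+1}+p^{-k})/(p+1)$, which gives
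\[
\sum_n\frac{\alpha_2(n)^2}{n^s}=\zeta(s-2)\zeta(s)\zeta(s+2)\prod_pW(p,p^{-s}),
\]
where $W(X,z)=1-2(X-1+X^{-1})z+z^2$. We show that the last product is not meromorphic at $s=1$, by Estermann's method \cite{Est}.

The equation $W(p,p^{-s})=0$ says that $p^s+p^{-s}=2(p-1+p^{-1})$. It has a real root $s_p>1$ with $p^{s_p}<2p$, so $s_p\to1$ as $p\to\infty$. For odd $p$ this root is irrational. Otherwise the left side would have $p$-adic valuation $-s_p$, while the right side has valuation $-1$.

Expand formally $W=\prod(1-X^az^b)^{e_{ab}}$, over $b\ge1$ and $|a|\le b$, with $e_{ab}\in\Z$. Given $\delta>0$, choose $B\ge2/\delta$. For $\Re s>1+\delta$, the function
\[
W(p,p^{-s})\prod_{b\le B,\ |a|\le b}(1-p^{a-bs})^{-e_{ab}}
\]
is holomorphic, and it is $1+O(p^{-2})$ as $p\to\infty$. So in that half-plane $\prod_pW(p,p^{-s})$ is the product of $\prod_{b\le B}\zeta(bs-a)^{-e_{ab}}$ with an absolutely convergent Euler product, which vanishes at every $s_p>1+\delta$. At an irrational $s>1$, each $\zeta(bs-a)$ is finite and non-zero. Hence the continuation to $\Re s>1$ vanishes at $s_p$ for all odd $p$, and these zeros accumulate at $1$.
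\end{proof}

\end{document}
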